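\documentclass{amsart}
\usepackage{amssymb}

\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\G{\Gamma}
\def\bs{\backslash}
\def\eps{\varepsilon}
\def\Fcal{{\mathcal F}}
\def\Hcal{{\mathcal H}}
\def\Jcal{{\mathcal J}}
\def\Ocal{{\mathcal O}}
\def\Pcal{{\mathcal P}}
\def\Xcal{{\mathcal X}}
\newcommand\dv{\operatorname{div}}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\proj{\operatorname{Proj}}
\newcommand\spec{\operatorname{Spec}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Automorphic forms with poles]{Automorphic forms with poles and the Hassett--Keel--Looijenga program}
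\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Laza and O'Grady on the birational models of the locally symmetric variety of the lattice $U^2\oplus D_{N-2}$, for every $N\ge 15$. We also establish finite generation and determine the wall crossing for every weighted arithmetic arrangement, in a ball or a domain of type IV, that satisfies Looijenga's condition.
\end{abstract}
\maketitle

\section{Motivation and goal}

Eisenstein built elliptic functions by summing $(z-\omega)^{-k}$ over the points $\omega$ of a lattice. One such series suffices to control all elliptic functions with poles on the lattice, for these make up a finite module over the algebra it generates. This is seen by induction on the order of the pole, and the induction works because the leading coefficient at a pole lives in one dimension less. We shall carry that argument over to automorphic forms with poles on a hyperplane arrangement.

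Such forms owe their interest to period maps. Looijenga \cite{L3} showed that the invariants of ternary quartics (of degree divisible by four) are the automorphic forms on Kond\=o's $6$-ball with poles on the hyperelliptic hyperplanes. Behind this lies his theory \cite{L1,L2} of an arithmetic arrangement $\Delta$ on a quotient $X$ of a ball or a domain of type IV. If the hyperplanes do not meet too much, in a sense that we recall in Section \ref{sec:models} under the name of \emph{Looijenga's condition}, then the algebra of forms with poles on $\Delta$ is finitely generated, and its Proj can be described. This condition fails for quartic surfaces, where the hyperplanes even cut out isolated points.

To get beyond it, Laza and O'Grady \cite{LO1} proposed to bound the order of the pole by $\beta$ times the weight, and to follow the models
\[
\proj R(X,\lambda+\beta\Delta)
\]
as $\beta$ grows. Here $\lambda$ is the automorphic line bundle and $R(X,\cdot)$ is the section ring, so that $\beta=0$ gives the Baily--Borel compactification. This is the Hassett--Keel--Looijenga program. They made it precise for the \emph{$D$-tower}, in which $X$ is the $N$-dimensional variety attached to $U^2\oplus D_{N-2}$. For $N=18$, $19$ and $20$ this is the period space of hyperelliptic quartic K3 surfaces, of quartic K3 surfaces, and of double EPW sextics modulo duality. They conjectured that for every $N\ge 15$ the rings in question are finitely generated, and that the model changes exactly at
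\[
\beta=\frac1{N-10},\ \frac1{N-12},\ \frac1{N-13},\ \dots,\ \frac12,\ 1,
\]
by a flip with an explicit arithmetic center if $\beta<1$ and by the contraction of $\Delta$ if $\beta=1$. They proved the case $N=18$ by variation of GIT quotients \cite{LO2}, and Ascher, DeVleming and Liu \cite{ADL} proved the case $N=19$ by means of K-stability. Both proofs produce the models as moduli spaces. As far as we know, even finite generation was open for all $N\ge 20$.

Our goal is to prove this conjecture for all $N\ge 15$ (Theorem \ref{thm:tower}). On the way we obtain finite generation, the walls and their centers for every arrangement that satisfies Looijenga's condition, whatever the multiplicities of its hyperplanes (Theorem \ref{thm:general}). This includes the finite generation recently conjectured by Hattori and Maeda \cite{HM} for rational elliptic surfaces. We use no moduli theory, and we do not give a modular interpretation of the models.

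In both cases we show that the algebra of forms with poles, graded by weight and pole order, is finite over a subalgebra whose generators have known zeros. Under Looijenga's condition it is enough to take the holomorphic forms and one Poincar\'e series for each orbit of intersections. The $D$-tower needs one more form. For $N\le 26$ this is a Borcherds product. For larger $N$ that product has unwanted poles, and Section \ref{sec:unimodular} is mainly concerned with removing them.

Several ingredients have a history. Poincar\'e series with poles on an arrangement occur in \cite{L1,L2}. Wang and Williams \cite[\S 2]{WW} use repeated restriction to hyperplanes to bound the order of a pole by the weight. The Borcherds product goes back, for small $N$, to Gritsenko \cite{Gr}, and it was Laza and O'Grady who saw that the resulting relation between divisors should govern the deepest flips.

\section{Automorphic forms with poles on an arrangement}\label{sec:forms}

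Let $K\subset\CC$ be a number field and $V_K$ a $K$-vector space with a nondegenerate form $z\cdot v$, linear in $z$. Put $V=\CC\otimes_K V_K$. We allow two cases. In the \emph{ball case}, $K$ is a CM field, the form is Hermitian of signature $(1,n)$, and $V_+$ is defined by $z\cdot z>0$. In the \emph{type IV case}, $K$ is totally real, the form is symmetric of signature $(2,n)$, and $V_+$ is a connected component of the set where $z\cdot z=0$ and $z\cdot\bar z>0$. At the other archimedean places the form must be definite.

Fix an arithmetic group $\G$ of isometries of $V_K$ that preserve $V_+$. We write $\DD=\PP(V_+)$ and $X=\G\bs\DD$, and we denote the Baily--Borel compactification by $X^*$. A \emph{form of weight $d$} is a $\G$-invariant meromorphic function on $V_+$ that is homogeneous of degree $-d$. It is a meromorphic section of the $d$th power of the orbifold line bundle $\lambda$.

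A subspace $L\subset V$ that is defined over $K$ and has negative definite orthogonal complement is of the same kind as $V$. We equip it with $L_+=L\cap V_+$ and with the arithmetic group $\G_L$ of elements of $\G$ that fix $L^\perp$ \emph{pointwise}. Put $n(L)=\dim\PP(L_+)$, and let $M^L$ be the graded algebra of holomorphic $\G_L$-forms on $L_+$.

\begin{definition}
We say that $L$ has the \emph{Koecher property} if $n(L)>0$ and the Baily--Borel boundary of $\G_L\bs\PP(L_+)$ is empty or of codimension $\ge2$.
\end{definition}

This holds whenever $n(L)\ge3$. It makes growth conditions automatic, so that $M^L$ is the finitely generated algebra of \cite{BB}. We always assume that $V$ has this property and write $M=M^V$. If $L$ has it too, then $M^L$ is a finite $M$-module, because $\G_L\bs\PP(L_+)\to X$ extends to a finite morphism of Baily--Borel compactifications compatible with $\lambda$.

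\subsection*{Arrangements and their flats}
An \emph{arrangement} $\Hcal$ is a finite union of $\G$-orbits of hyperplanes $H=v_H^\perp$ with $v_H\in V_K$ and $v_H\cdot v_H<0$. We take the $v_H$ from finitely many $\G$-orbits, one for each orbit in $\Hcal$, and put $f_H(z)=z\cdot v_H$. Then $\G$ permutes the $f_H$ up to roots of unity in $K$. The $H_+$ are locally finite on $V_+$. We fix $\G$-invariant multiplicities $a_H\in\ZZ_{>0}$ and put $\Delta=\sum_H a_HH_+$. We also write $\Delta$ for the $\QQ$-divisor on $X$ of which this is the pull-back.

A \emph{flat} is an intersection of members of $\Hcal$ that meets $V_+$, with $V$ counted as the empty intersection. For a flat $L$ we put
\[
s(L)=\sum_{H\supset L}a_H,\qquad p_L=\prod_{H\supset L}f_H^{a_H},\qquad
\Delta_L=\sum_{H\not\supset L}a_H\,(H\cap L_+).
\]
There are finitely many $\G$-orbits of flats. Indeed, $L^\perp$ has a basis of vectors $v_H$, the Cauchy--Schwarz inequality leaves finitely many possibilities for its Gram matrix, and the tuples of lattice vectors with a given nondegenerate Gram matrix form finitely many orbits \cite{BHC}. For the same reason, the flats of codimension one in $L$ form finitely many $\G_L$-orbits.

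\subsection*{Restriction to a flat}
Let $A_{d,m}$ be the space of forms $F$ of weight $d$ with $\dv F+m\Delta\ge0$. Our object of study is the bigraded normal domain
\[
R=\bigoplus_{d\in\ZZ,\ m\ge0}A_{d,m}.
\]
By the \emph{zeros} of $F\in A_{d,m}$ we shall always mean its zeros as a section of $d\lambda+m\Delta$, that is, the support of $\dv F+m\Delta$.

For a flat $L$, let $A^L_{d,m}$ be the space of $\G_L$-forms $F$ on $L_+$ of weight $d-ms(L)$ with $\dv F+m\Delta_L\ge0$, and let $R^L$ be the direct sum of these spaces over $d\in\ZZ$ and $m\ge0$. The shift in the weight makes
\[
\rho_L:R\to R^L,\qquad F\in A_{d,m}\mapsto (p_L^mF)|_{L_+},
\]
a homomorphism of bigraded algebras. The zeros of $\rho_LF$ are the zeros of $F$ on $L_+$. We denote by $t_L\in A^L_{s(L),1}$ the constant function $1$. Its divisor of zeros is $\Delta_L$.

\begin{lemma}\label{lem:series}
If $k$ is sufficiently large and divisible, then for every flat $L$ the series
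\[
E_L=\sum_{L''\in\G L}p_{L''}^{-k}
\]
defines an element of $A_{ks(L),k}$, and $\rho_LE_L=t_L^k$. If $L'\notin\G L$ is a flat with $s(L')\ge s(L)$, then $\rho_{L'}E_L=0$.
\end{lemma}

\begin{proof}
Let $B\subset V_+$ be compact and put $\delta_H=\min_B|f_H|$. A point $z\in B$ determines a maximal positive definite subspace, namely $\CC z$ or the plane spanned by $\re z$ and $\im z$. The projection of $v_H$ to that subspace has length comparable to $|f_H(z)|$. Since $v_H\cdot v_H$ is bounded, the length of $v_H$ for a fixed norm on $V$ is $O(1+\delta_H)$. The $v_H$ lie in a lattice of $\RR\otimes_\QQ V_K$ and are bounded at the other places. So the number of $H$ with $\delta_H\le r$ is $O(r^c)$ as $r\to\infty$, with $c$ independent of $B$.

Hence the set $\Hcal_B$ of $H$ with $\delta_H\le1$ is finite, and $\sum_{H\notin\Hcal_B}\delta_H^{-k}$ converges for $k>c$. Put $p=\prod_{H\in\Hcal_B}f_H^{a_H}$. A flat is determined by the set of hyperplanes that contain it, and therefore
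\[
\sum_{L''}\max_B|p/p_{L''}|^k\le\prod_{H\in\Hcal_B}\bigl(1+\max_B|f_H|^{ka_H}\bigr)\prod_{H\notin\Hcal_B}\bigl(1+\delta_H^{-k}\bigr)<\infty .
\]
This gives the convergence and the bound on the poles. The sum is $\G$-invariant if $k$ kills the roots of unity of $K$.

For any flat $L'$, the term $(p_{L'}/p_{L''})^k$ vanishes on $L'_+$ unless every member of $\Hcal$ through $L'$ contains $L''$, that is, unless $L''\subset L'$. When $s(L')\ge s(L'')$, this forces $L''=L'$. Both restriction formulas follow.
\end{proof}

We fix such a $k$. Note that $E_V=t_V^k$.

\subsection*{Induction on the order of the pole}

\begin{proposition}\label{prop:induction}
Let $S\subset R$ be a finitely generated bigraded subalgebra containing $M$, and let $L$ be a flat with the Koecher property. Then $R^L$ is a finite $S$-module in either of the following cases:
\begin{enumerate}
\item[(i)] $E_L\in S$, and $R^{L'}$ is a finite $S$-module for every flat $L'$ of codimension one in $L$;
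\item[(ii)] $S$ contains an element $G\in A_{d,m}$ with $m>0$ that has no zero on $L_+$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The element $E_L$ acts on $R^L$ as $t_L^k$ and raises the degree $m$. By the graded Nakayama lemma it is enough to show that $R^L/t_L^kR^L$ is finite over $S$, and hence it is enough to show this for $R^L/t_LR^L$. Let $N_0\subset R^L$ be the part with $m>0$. As $R^L/N_0=M^L$ is finite over $M$, we are left with $N_0/t_LR^L$.

Choose $\G_L$-invariant divisors $0=D_0<D_1<\dots<D_r=\Delta_L$ such that each $D_{i+1}-D_i$ is reduced and consists of a single $\G_L$-orbit of hyperplane sections. Let $N_i\subset N_0$ be the ideal spanned by the $F\in A^L_{d,m}$, $m>0$, with $\dv F+m\Delta_L\ge D_i$. Then $N_r=t_LR^L$.

Let $L'_+$ be a component of $D_{i+1}-D_i$, let $c$ be its multiplicity in $D_i$, and choose $H\in\Hcal$ with $L'=L\cap H$. Taking the leading coefficient,
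\[
F\in N_i\cap A^L_{d,m}\ \mapsto\ \bigl(f_H^{-c}\,(p_{L'}/p_L)^mF\bigr)\big|_{L'_+}\in A^{L'}_{d+c,m},
\]
defines an $S$-linear map $N_i\to R^{L'}$. (The result is $\G_{L'}$-invariant because that group fixes every $f_{H'}$ with $H'\supset L'$.) Since the elements of $N_i$ are $\G_L$-invariant, the kernel is $N_{i+1}$. So $N_i/N_{i+1}$ embeds in a finite module over the noetherian ring $S$, and is finite.

(ii) Let $R^L_j=\bigoplus_eA^L_{e,j}$. Multiplication by $\rho_LG$ maps $R^L_j$ bijectively onto $R^L_{j+m}$. In particular $R^L_m\cong M^L$ is finite over $M$. For $j<m$, multiplication by $t_L^{m-j}$ embeds $R^L_j$ in $R^L_m$, so that $R^L_j$ is finite over $M$ as well. Hence $R^L$ is finite over $M[G]$.
\end{proof}

\section{The associated compactifications}\label{sec:models}

In the first two subsections we suppose that $R$ is finite over a subalgebra $S$ generated by $M$ and by finitely many homogeneous elements of degree $(d,m)$ with $d\ge0$ and $m>0$, one of which is $E_V$. These elements, together with a finite set of generators of $M$ of positive weight, will be called \emph{the generators}. The \emph{slope} of an element of $A_{d,m}$ is $d/m$. So $E_L$ has slope $s(L)$ and the generators of $M$ have slope $\infty$.

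\subsection*{Slopes and walls}
For a rational $s>0$, the subalgebra $\bigoplus_{d=sm}A_{d,m}$ of $R$ is finitely generated. It is a Veronese subring of the domain $R(X,\lambda+\beta\Delta)$ with $\beta=1/s$, which is therefore finitely generated too. It is convenient to use $s$ as the parameter and to put
\[
X(s)=\proj R(X,\lambda+s^{-1}\Delta).
\]
This normal projective variety is a GIT quotient of $Y=\spec R$ by the torus $T=(\CC^\times)^2$ that acts through the bigrading. We spell out what the theory of variation of quotients \cite{Th} amounts to here.

We disregard the vertex of $Y$, where all generators vanish. For any other $y\in Y$, let $\sigma_-(y)$ and $\sigma_+(y)$ be the least and the greatest slope of a generator that is nonzero at $y$. If an element of $R$ of slope $s$ is nonzero at $y$, then a homogeneous equation of integral dependence shows that some monomial in the generators of slope $s$ is nonzero at $y$. So the semistable locus for $X(s)$ is
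\[
Y^{ss}(s)=\{\sigma_-\le s\le\sigma_+\}.
\]
The generators define a finite equivariant map from $Y$ to a linear representation of $T$. From this we see that the points with $\sigma_-<s<\sigma_+$ are stable, and that every other semistable point has in its orbit closure a point with $\sigma_-=\sigma_+=s$. Let $\Phi_s\subset X(s)$ be the image of the latter points.

Write $s_\pm=s\pm\eps$, with $\eps>0$ small. The inclusions of semistable loci give morphisms
\[
X(s_+)\xrightarrow{\ \pi_+\ }X(s)\xleftarrow{\ \pi_-\ }X(s_-),
\]
which are isomorphisms over the complement of $\Phi_s$, and
\begin{equation}\label{eq:center}
\pi_+^{-1}\Phi_s=\bigl(\{\sigma_-\ge s\}\cap Y^{ss}(s_+)\bigr)/T .
\end{equation}
We call $s$ a \emph{wall} if $\pi_+$ and $\pi_-$ are not both isomorphisms. A wall must be a value of $\sigma_-$.

On $Y^{ss}(s_\pm)$ the stabilizers are finite, so that $\lambda$ and $\Delta$ define $\QQ$-line bundles on $X(s_\pm)$. As $s_\pm\lambda+\Delta$ is ample and $s\lambda+\Delta$ comes from $X(s)$, we find that $-\Delta$ is $\pi_+$-ample and $\Delta$ is $\pi_-$-ample. So if at a wall both maps are small, then $X(s_+)\dashrightarrow X(s_-)$ is a \emph{flip}. Likewise, if $s$ exceeds the finite slopes of the generators, then there is a morphism $X(s)\to X^*$ for which $\Delta$ is relatively ample.

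Let $W_s\subset V_+$ be the set of common zeros of the generators of slope $<s$.

\begin{lemma}\label{lem:small}
The open set $X-\G\bs\PP(W_s)$ embeds as an open subset in $X(s)$. If $W_s$ has codimension $\ge2$, then so has the complement of the image, and $\pi_\pm$ are small.
\end{lemma}

\begin{proof}
Let $g$ be a generator of slope $<s$. We can choose $c$ and $e$ such that the elements of $g^cM_e$ have slope $s$ and $M_e$ embeds $X^*$ in a projective space. So the map $X\dashrightarrow X(s)$ is regular where $g\ne0$, and there its composite with a projection is an open embedding in $X^*$. It is birational, so the first assertion follows from Zariski's main theorem.

If $W_s$ has codimension $\ge2$, then every section of $d\lambda+m\Delta$ over this open set lies in $A_{d,m}$. Hence the sections of high powers of the polarization of $X(s)$ over this open set extend to $X(s)$. A divisor in the complement would give sections with a pole along it, so there is none. The same applies to $X(s_\pm)$, because $W_{s_+}\subset W_{s_-}=W_s$.
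\end{proof}

\subsection*{Zeros at infinity}
To identify \eqref{eq:center} we must exclude components that cannot be seen on $X$. For $W\subset V_+$, let $Y(W)\subset Y$ be defined by the homogeneous elements of $R$ that vanish on $W$. It does not change if we replace $W$ by $\G W$. If $W$ is an irreducible analytic cone not contained in $W_{s_+}$, then $(Y(W)\cap Y^{ss}(s_+))/T$ is the strict transform in $X(s_+)$ of the image of $W$ in $X$; we simply call it the strict transform of $W$. Let $Y_\infty=\{\sigma_-=\infty\}$. This is the common zero set of the $A_{d,m}$ with $m>0$, and it does not meet any $Y^{ss}(s)$.

\begin{lemma}\label{lem:zeros}
Let $L$ be a flat with the Koecher property for which $R^L$ is finite over $R$. If $g\in R$ is homogeneous and $W$ is its set of zeros on $L_+$, then
\[
Y(L_+)\cap\{g=0\}\subset Y_\infty\cup Y(W).
\]
\end{lemma}

\begin{proof}
We may assume $\rho_Lg\ne0$. By the Koecher property, its divisor of zeros is algebraic modulo $\G_L$, and so has bounded multiplicities. Let $y\notin Y_\infty\cup Y(W)$. Then there is an $F\in A_{d,m}$ with $m>0$ that vanishes on $W$ but not at $y$. A high power of $\rho_LF$ is divisible by $\rho_Lg$ in $R^L$. Since $\spec R^L$ maps onto $Y(L_+)$, it follows that $F$ vanishes on $Y(L_+)\cap\{g=0\}$. So $y$ is not in that set.
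\end{proof}

\begin{corollary}\label{cor:zeros}
Suppose that every flat $L$ with $s(L)<s$ has the Koecher property and has $R^L$ finite over $R$. Then the common zero set in $Y$ of the $E_L$ with $s(L)<s$ is
\[
Y_\infty\cup\bigcup_{s(L)\ge s}Y(L_+).
\]
\end{corollary}

\begin{proof}
These series vanish on this set by Lemma \ref{lem:series}. Conversely, let $y\notin Y_\infty$ be a common zero, and take a minimal flat $L$ with $y\in Y(L_+)$. If $s(L)<s$, then we apply Lemma \ref{lem:zeros} to $E_L$. Its zeros on $L_+$ make up finitely many orbits of smaller flats, which contradicts the minimality of $L$.
\end{proof}

\subsection*{Arrangements satisfying Looijenga's condition}
We say that $\Hcal$ satisfies \emph{Looijenga's condition} if all its flats have the Koecher property. In the type IV case this is the hypothesis of \cite[Cor.~7.5]{L2}, in the form given in \cite[Condition 2.1]{WW}. In the ball case it holds as soon as the boundary of Looijenga's compactification has codimension $>1$. For a flat without the Koecher property is then a line, or a plane containing a rational isotropic line, and either gives a boundary divisor by \cite[Cor.~3.5]{L3}.

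\begin{theorem}\label{thm:general}
Let $\Hcal$ satisfy Looijenga's condition, and let the multiplicities $a_H$ be arbitrary.
\begin{enumerate}
\item[(i)] The algebra $R$ is finite over the subalgebra generated by $M$ and the series $E_L$. In particular, $R(X,\lambda+\beta\Delta)$ is finitely generated for every rational $\beta\ge0$.
\item[(ii)] The walls are precisely the numbers $s(L)$, where $L\ne V$ is a flat.
\item[(iii)] At a wall $s$, the exceptional locus of $\pi_+$ is the union of the strict transforms of the flats with $s(L)=s$, and each of these is contracted to a point. If $s>\max a_H$, then the wall crossing is a flip.
\end{enumerate}
\end{theorem}

\begin{proof}
There are finitely many $E_L$. Proposition \ref{prop:induction}(i) and induction on $n(L)$ show that every $R^L$ is finite over this subalgebra, which gives (i).

By Corollary \ref{cor:zeros}, $\{\sigma_-\ge s\}$ is the union of $Y_\infty$ and the $Y(L_+)$ with $s(L)\ge s$. Those with $s(L)>s$ miss $Y^{ss}(s_+)$. If $s(L)=s$, then $E_L$ is not identically zero on $L_+$, so that $L_+\not\subset W_{s_+}$. Thus \eqref{eq:center} is the union of the strict transforms of these flats.

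The only generator of slope $\le s$ that survives on such an $L_+$ is $E_L$. So the part of $\rho_L(R)$ of slope $s$ is integral over $\CC[t_L^k]$, and its Proj is a point. As $n(L)>0$, this strict transform is exceptional. This proves (ii) and the first part of (iii). For $s>\max a_H$ the set $W_s$ has codimension $\ge 2$, and Lemma \ref{lem:small} applies.
\end{proof}

\begin{remark}
For plane quartics the hyperplanes are disjoint in $V_+$ \cite[Lemma 4.5]{L3}. There is then a single wall, and the algebra of invariants considered in \cite{L3} is finite over the subalgebra generated by the holomorphic forms and $\sum_Hf_H^{-k}$.

For rational elliptic surfaces, Looijenga's compactification is Miranda's GIT quotient and its boundary has codimension $>1$ \cite{L1}. So Theorem \ref{thm:general}(i) gives the finite generation asserted in \cite[Conj.~1.1]{HM}. That conjecture also asks for a modular interpretation of the models, about which we have nothing to say.
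\end{remark}

\section{An extension theorem for unimodular lattices}\label{sec:unimodular}

We now take $K=\QQ$ and let $\Lambda\subset V_\QQ$ be a unimodular lattice of signature $(2,n)$ with $n\ge4$. For $\G$ we take all the isometries of $\Lambda$ that preserve $V_+$. A \emph{mirror} is a hyperplane $e^\perp$ with $e\in\Lambda$ and $e\cdot e=-1$. The reflection in it belongs to $\G$.

Two distinct mirrors that meet in $V_+$ have $|e\cdot e'|<1$, and so they are orthogonal. Hence the mirrors have normal crossings on $V_+$. If $L=e_1^\perp\cap\dots\cap e_j^\perp$ is an intersection of $j$ distinct mirrors that meets $V_+$, then
\[
\Lambda=\Lambda_L\perp\ZZ e_1\perp\dots\perp\ZZ e_j,\qquad \Lambda_L:=\Lambda\cap L .
\]
So $\Lambda_L$ is unimodular and $\G_L$ is its full group. The other mirrors that meet $L_+$ cut out the mirrors of $\Lambda_L$.

\subsection*{Obstructions at the cusps}
Choose a neat normal subgroup $\G'\subset\G$ of finite index and put $X'=\G'\bs\DD$. A sheaf $\Fcal$ on the orbifold $\Xcal=[\G\bs\DD]$ will be a $\G/\G'$-equivariant coherent algebraic sheaf on $X'$, and $H^i(\Xcal,\Fcal)=H^i(X',\Fcal)^\G$. Since $\DD$ is Stein, the analytic class underlying $\xi\in H^1(\Xcal,\Fcal)$ is given by a cocycle $(\xi_\gamma)_{\gamma\in\G}$ of analytic sections of $\Fcal$ over $\DD$.

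Let $\ell\in\Lambda$ be a primitive isotropic vector and $P_\ell\subset\G$ its stabilizer. Normalizing by $z\cdot\ell=1$ and reducing modulo $\ell$ identifies $\DD$ with the tube
\[
\{Z\in V/\CC\ell:\ Z\cdot\ell=1,\ \im Z\in C\},
\]
where $C$ is a component of the positive cone in $\ell_\RR^\perp/\RR\ell$. The group $P_\ell$ acts on it by real affine maps and contains a lattice of translations. The normalization also trivializes $\lambda$, in a $P_\ell$-equivariant way.

A homomorphism $P_\ell\to\CC$ may contribute to $H^1(\Xcal,\lambda^w)$, however large $w$ is. The following substitute for a vanishing theorem gets around this.

\begin{proposition}\label{prop:cusps}
For $w$ large enough the following holds. Let $\xi\in H^1(\Xcal,\lambda^w)$, and suppose that for every $\ell$ there is a holomorphic function $F$ on the complement of the mirrors in the tube such that $\xi_\gamma=\gamma F-F$ for all $\gamma\in P_\ell$. Then $\xi=0$.
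\end{proposition}

\begin{proof}
Take a smooth projective $\G/\G'$-equivariant toroidal compactification $\bar X$ of $X'$ with normal crossing boundary $D$, and let $\pi:\bar X\to X'^*$ be the map to the Baily--Borel compactification \cite{AMRT}. The bundle $\lambda$ extends to an ample line bundle on $X'^*$, and $\omega_{\bar X}(D)=\pi^*\lambda^n$ by \cite{Mu}.

\smallskip
\emph{Step 1: $\xi$ is determined by its germs at the zero-dimensional cusps.}
The Grauert--Riemenschneider theorem says that $R^i\pi_*\omega_{\bar X}=0$ for $i>0$. We draw two conclusions from it. First, $R^i\pi_*\Ocal(-D)=0$ for $i>0$, and so
\[
R^1\pi_*\Ocal_{\bar X}=R^1\pi_*\Ocal_D .
\]
Second, by local duality, the local cohomology of the complex $R\pi_*\Ocal_{\bar X}$ at a point of codimension $c$ vanishes in degrees $<c$. The boundary of $X'^*$ has codimension $n-1\ge3$, and therefore $H^1(X',\lambda^w)=H^1(\bar X,\pi^*\lambda^w)$. (This is a case of Lan's higher Koecher principle \cite{Lan}.) The Leray sequence and Serre vanishing now give, for large $w$,
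\[
H^1(X',\lambda^w)=H^0(X'^*,R^1\pi_*\Ocal_D\otimes\lambda^w).
\]

A boundary curve of $X'^*$ corresponds to a primitive isotropic sublattice $J\subset\Lambda$ of rank two. Over this curve, $D$ is a smooth family of abelian varieties whose tangent spaces are $(J^\perp/J)_\CC$ tensored with a line that depends only on $J$ and the point of the curve. So $R^1\pi_*\Ocal_D$ is a vector bundle there. As $\Lambda$ is unimodular, $J$ lies in a unimodular sublattice of signature $(2,2)$. The involution that is $1$ on this sublattice and $-1$ on its complement belongs to $\G$. It fixes the curve pointwise, acts trivially on $\lambda$ along it, and acts as $-1$ on the vector bundle. Since $\xi$ is invariant, it vanishes along the curve. So $\xi$ is supported at the zero-dimensional cusps.

\smallskip
\emph{Step 2: these germs are topological.}
Let $x$ be the cusp defined by $\ell$. We pass to the analytic topology and trivialize $\lambda$ near $x$ as above. The germ $\xi_x$ is supported at $x$, so it extends by zero to a global section of $R^1\pi_*\Ocal_D$. As $\pi(D)$ has dimension one, $H^2(\pi(D),\pi_*\Ocal_D)=0$, and this section lifts to $H^1(D,\Ocal_D)$. By the Hodge theory of projective normal crossing varieties, $H^1(D,\CC)\to H^1(D,\Ocal_D)$ is onto. Hence $\xi_x$ is the image of a class
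\[
\kappa\in H^1(\pi^{-1}x,\CC)=(R^1\pi_*\CC_{\bar X})_x .
\]
By averaging we can take $\kappa$ invariant under $P_\ell$.

Put $P'_\ell=P_\ell\cap\G'$. The cusp has arbitrarily small neighborhoods $U$ with $U\cap X'=P'_\ell\bs\Omega$, where $\Omega=\{\im Z\in\Omega_0\}$ for a $P_\ell$-invariant open set $\Omega_0\subset C$ with $\Omega_0+C\subset\Omega_0$ \cite[III.6]{AMRT}. Such an $\Omega$ is contractible. We take $U$ so small that $\kappa$ is defined, invariant and equal to $\xi$ over $\pi^{-1}U$, and that $y\cdot y>1$ on $\Omega_0$. The restriction of $\kappa$ to $U\cap X'$ is then given by a homomorphism $c:P_\ell\to\CC$, and there is a holomorphic function $g$ on $\Omega$ with
\[
\xi_\gamma=c(\gamma)+\gamma g-g\qquad(\gamma\in P_\ell).
\]
Here we passed from $P'_\ell$ to $P_\ell$ by transfer. Removing a divisor from a manifold is injective on $H^1(\cdot,\CC)$, so it remains to show that $c=0$.

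\smallskip
\emph{Step 3: $c$ vanishes.}
A mirror $e^\perp$ that meets $\Omega$ has $e\cdot\ell=0$. To see this, let $z\in e^\perp$ be normalized and put $y=\im z$. The projection of $\ell$ to the negative definite space $\{\re z,\im z\}^\perp$ has norm $-1/(y\cdot y)$. That space contains $e$, so the integer $e\cdot\ell$ satisfies $(e\cdot\ell)^2\le1/(y\cdot y)<1$.

The mirrors with $e\cdot\ell=0$ divide $C$ into chambers. Their reflections lie in $P_\ell$ and generate a group that permutes the chambers transitively. If $\sigma$ is a chamber, then $\sigma\cap\Omega_0$ is nonempty and connected, because $\Omega_0+C\subset\Omega_0$. Over this set the function $h=F-g$ is holomorphic, and $\gamma h-h=c(\gamma)$ for $\gamma\in P_\ell$.

On the lattice of translations, $c$ is a linear form invariant under an arithmetic subgroup of $\mathrm O(1,n-1)$, and so it is zero. Thus $h$ has a Fourier expansion over each $\sigma\cap\Omega_0$. The constant terms $h_\sigma$ satisfy
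\[
h_{\gamma^{-1}\sigma}-h_\sigma=c(\gamma)\qquad(\gamma\in P_\ell).
\]
Now $c$ vanishes on reflections, as these have finite order. So $h_\sigma$ is independent of $\sigma$, and hence $c=0$.
\end{proof}

\subsection*{A Borcherds product}
From here on $\Lambda$ is the \emph{odd} unimodular lattice of signature $(2,N)$, with $N\ge15$. Recall that a vector $\chi$ of a unimodular lattice is \emph{characteristic} if $\chi\cdot v\equiv v\cdot v\pmod 2$ for all $v$. In signature $(2,n)$ we then have $\chi\cdot\chi\equiv2-n\pmod8$. The zero vector is characteristic precisely when the lattice is even.

\begin{lemma}\label{lem:product}
For $m>0$ sufficiently divisible there is a form $\Psi$ of weight $m(N-14)$ with
\[
\dv\Psi=-m\sum_{\pm e}e^\perp+m\sum_{\pm\chi}b(\chi\cdot\chi)\,\chi^\perp .
\]
Here $e$ runs over the vectors of norm $-1$ and $\chi$ over the characteristic vectors with $10-N\le\chi\cdot\chi<0$. The numbers $b(\nu)$ are rational, with $b(10-N)=2^{13-N}$ and $b(18-N)=2^{13-N}(26-N)$.
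\end{lemma}

\begin{proof}
Let $\Lambda_0\subset\Lambda$ be the even sublattice. Its discriminant group consists of $0$, the class of the odd vectors, and two classes made up of the vectors $\chi/2$. For $r>0$ with $r\equiv2-N\pmod8$, its discriminant form is that of the even sublattice of $\ZZ^r$, with the odd classes corresponding. Given functions $\phi_2,\phi_3,\phi_4$, write $[\phi_i]$ for the vector with components
\[
\tfrac12(\phi_3+\phi_4),\quad\tfrac12(\phi_3-\phi_4),\quad\tfrac12\phi_2,\quad\tfrac12\phi_2
\]
at these four classes. Put $\theta_2=\sum q^{(j+1/2)^2/2}$, $\theta_3=\sum q^{j^2/2}$ and $\theta_4=\sum(-1)^jq^{j^2/2}$. Then $[\theta_i^r]$ is the theta series of the even sublattice of $\ZZ^r$, and so it is modular of weight $r/2$ for the Weil representation of $\Lambda_0$.

Let $Q$ be the normalized Eisenstein series of weight $4$, and put $\epsilon_3=1$ and $\epsilon_2=\epsilon_4=-1$. The classical relations $\theta_3^4=\theta_2^4+\theta_4^4$, $2Q=\theta_2^8+\theta_3^8+\theta_4^8$ and $\theta_2\theta_3\theta_4=2\eta^3$ give
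\[
\theta_i^4(\theta_i^8-Q)=16\epsilon_i\eta^{12},\qquad\text{whence}\qquad
\theta_i^{-8}=2^{-8}\eta^{-24}(\theta_i^8-Q)^2 .
\]
Now take
\[
\phi_i=\epsilon_i\,\theta_i^{14-N}\eta^{-12}=\tfrac1{16}\,\eta^{-24}\,\theta_i^{18-N}(\theta_i^8-Q).
\]
By these identities $[\phi_i]$ is a combination of theta series $[\theta_i^r]$ with coefficients in $\QQ[Q,\eta^{-24}]$. So it is a weakly holomorphic modular form of weight $1-N/2$ for the same representation. Its first two components are $2(14-N)+O(q)$ and $q^{-1/2}+O(q^{1/2})$, and the other two are
\[
-\sum_\nu b(\nu)q^{\nu/8}=-2^{13-N}q^{(10-N)/8}\bigl(1+(26-N)q+\cdots\bigr).
\]

Given such a modular form with integral coefficients $c_v(\cdot)$ in nonpositive degree, Borcherds \cite[Thm.~13.3]{Bo} constructs a meromorphic form of weight $c_0(0)/2$ with divisor $\sum c_v(v\cdot v/2)\,v^\perp$, summed over the pairs $\pm v\in\Lambda_0^*$ of negative norm. It transforms with a character under the isometries that preserve the input and $V_+$. We apply this to $-m[\phi_i]$, which is preserved by $\G$. As $\G$ has finite abelianization, the character is trivial for $m$ sufficiently divisible.
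\end{proof}

\subsection*{Removing the unwanted poles}
For $N\le26$ only the two coefficients named in the lemma can occur, and $\Psi$ has no poles off the mirrors. For $N>26$ it does have other poles, but these stay away from the deep intersections of the mirrors.

\begin{theorem}\label{thm:G}
For $m$ sufficiently large and divisible there is a form $G$ of weight $m(N-14)$, holomorphic off the mirrors and with poles of order at most $m$ along them, that has the following property. Let $L$ be an intersection of mirrors with $10\le n(L)\le14$. Then the set of zeros of $G$ on $L_+$ is the union of the $L_+\cap\chi'^\perp$, where $\chi'$ runs over the characteristic vectors of $\Lambda_L$ of norm $10-n(L)$.

In particular, if $n(L)=10$, then $G$ has no zero on $L_+$ when $\Lambda_L$ is odd, and vanishes on $L_+$ when $\Lambda_L$ is even.
\end{theorem}

\begin{proof}
We first show that $\Psi$ behaves in this way near $L_+$. Write $n=n(L)$ and $L=e_1^\perp\cap\dots\cap e_{N-n}^\perp$. A characteristic vector of $\Lambda$ has the form $\chi=\chi'+\sum c_ie_i$, with $\chi'$ characteristic in $\Lambda_L$ and all $c_i$ odd. If $\chi\cdot\chi\ge10-N$, then
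\[
\chi'\cdot\chi'=\chi\cdot\chi+\sum c_i^2\ \ge\ 10-n,\qquad \chi'\cdot\chi'\equiv10-n\pmod8 .
\]
For $\chi^\perp$ to meet $L_+$ we need $\chi'\cdot\chi'\le0$. As $18-n>0$, this forces $\chi'\cdot\chi'=10-n$ and $\chi\cdot\chi=10-N$. Conversely, every $\chi'$ of norm $10-n$ arises from such a $\chi$. Since $b(10-N)>0$, the form $\Psi$ has near $L_+$ only the permitted poles, and it has the stated zeros on $L_+$. The last sentence of the theorem follows from the rest, because no point of $L_+$ is orthogonal to a nonzero real isotropic vector.

\smallskip
Put $d=m(N-14)$. Let $\Pcal$ be the invertible sheaf on $\Xcal$ of sections of $\lambda^d$ with poles of order $\le m$ along the mirrors, and let $\Sigma$ be the locus of points that lie on at least $N-14$ mirrors. By the above, $\Psi$ is a rational section of $\Pcal$ that is regular near $\Sigma$. It suffices to find a global section of $\Pcal$ that agrees with $\Psi$ on $\Sigma$.

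An \emph{exponent} $\mu$ will consist of $j\le N-15$ mutually orthogonal mirrors $e_1^\perp,\dots,e_j^\perp$, together with integers $1\le\mu_i\le m$. We write $|\mu|=\sum\mu_i$, $L_\mu=\bigcap e_i^\perp$ and $u^{-\mu}=\prod(z\cdot e_i)^{-\mu_i}$. Let $\Jcal_r\subset\Pcal$ be generated by the $u^{-\mu}\lambda^{d-|\mu|}$ with $|\mu|\le r$, so that $\Jcal_{-1}=0$ and $\Jcal_0=\lambda^d$. Put $\Jcal=\Jcal_{m(N-15)}$. Locally the mirrors are coordinate hyperplanes and these sheaves are spanned by Laurent monomials. This makes the following two facts clear:
\begin{enumerate}
\item[(a)] $\Jcal=\Pcal$ away from $\Sigma$, and the sections of $\Jcal$, viewed in $\Pcal$, vanish on $\Sigma$;
\item[(b)] over $\DD$ we have $\Jcal_r/\Jcal_{r-1}=\bigoplus_{|\mu|=r}u^{-\mu}\,\lambda^{d-r}|_{\PP(L_{\mu,+})}$.
\end{enumerate}
By (a), $\Psi$ defines a global section of $\Pcal/\Jcal$, and any lift to $\Pcal$ will serve as $G$. The obstruction to lifting lies in the kernel of $H^1(\Xcal,\Jcal)\to H^1(\Xcal,\Pcal)$. We show by induction on $r\le m(N-15)$ that $H^1(\Xcal,\Jcal_r)\to H^1(\Xcal,\Pcal)$ is injective.

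Let $\xi$ be in the kernel, so that $\xi_\gamma=\gamma F-F$ for an analytic section $F$ of $\Pcal$ over $\DD$. It is enough to prove that $\xi$ maps to zero in $H^1(\Xcal,\Jcal_r/\Jcal_{r-1})$. For then it comes from a class in $H^1(\Xcal,\Jcal_{r-1})$ to which the induction hypothesis applies.

Let $|\mu|=r$ and $L=L_\mu$, and let $\Xcal_L$ be the orbifold of $\Lambda_L$. By (b), $\xi$ has a component $\xi^\mu\in H^1(\Xcal_L,\lambda^{d-r})$. Since $\G_L$ has finite index in the stabilizer of $\mu$, the image of $\xi$ vanishes if all these components do. We have $n(L)\ge15$ and $d-r\ge m$, and the $\Lambda_L$ fall into finitely many isometry classes. So for large $m$, Proposition \ref{prop:cusps} is available for every $\xi^\mu$.

To verify its hypothesis, let $\ell\in\Lambda_L$ be primitive isotropic. On the tube for $\Lambda$ we use as coordinates the projection $Z'$ to $L/\CC\ell$ and the functions $u_i=z\cdot e_i$. The stabilizer of $\ell$ in $\G_L$ fixes the $u_i$ and acts on $Z'$ as it does on the tube for $\Lambda_L$. Let $F^\mu(Z')$ be the coefficient of $u^{-\mu}$ in the Laurent expansion of $F$ at $u=0$. It is holomorphic off the mirrors of $\Lambda_L$. For a section of $\Jcal_r$, the coefficient of $u^{-\mu}$ is its $\mu$-component in (b). Taking that coefficient in $\xi_\gamma=\gamma F-F$ therefore gives $\xi^\mu_\gamma=\gamma F^\mu-F^\mu$ for $\gamma$ in this stabilizer. Hence $\xi^\mu=0$.
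\end{proof}

\section{The $D$-tower}

We keep $\Lambda$ and $\G$. The even sublattice of $\Lambda$ is $U^2\oplus D_{N-2}$. Among its isometries that preserve $V_+$, the group $\G$ consists of those that fix the class of the odd vectors in the discriminant group. So $X$ is the variety $\Fcal(N)$ of \cite{LO1}.

\subsection*{The arrangement}
Let $\Hcal$ consist of the mirrors and of the hyperplanes $\chi^\perp$ with $\chi$ characteristic of norm $-2$, all with multiplicity one. The latter exist only if $N\equiv4\pmod8$, and then they give the unigonal divisor $H_u$ of \cite{LO1}. For $N\equiv3\pmod8$ that divisor is given by the mirrors $e^\perp$ with $e$ characteristic. The remaining mirrors give the hyperelliptic divisor $H_h$. The map $\DD\to X$ ramifies with order two along each of these hyperplanes. So on $X$ our $\Delta$ equals $(H_h+H_u)/2$ if $N\equiv3,4\pmod8$ and $H_h/2$ otherwise. This is the divisor $\Delta(N)$ of \cite{LO1}.

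\begin{lemma}\label{lem:flats}
Every flat $L$ is of one of the following kinds:
\begin{enumerate}
\item[(a)] an intersection of $s(L)$ mutually orthogonal mirrors, so that $n(L)=N-s(L)$;
\item[(b)] a hyperplane $\chi^\perp$ with $\chi\cdot\chi=-2$, so that $s(L)=1$;
\item[(c)] an intersection of two mirrors with $\Lambda_L$ even, in which case $s(L)=4$.
\end{enumerate}
The last two occur only if $N\equiv4\pmod8$, and then they have $s(L)<N-14$.
\end{lemma}

\begin{proof}
If $L$ lies in no $\chi^\perp\in\Hcal$ with $\chi\cdot\chi=-2$, then we are in case (a). Suppose that $L$ lies in such a $\chi^\perp$ and in some other member of $\Hcal$. We claim that $L$ lies in a mirror. If the other member is $\tilde\chi^\perp$ with $\tilde\chi$ characteristic of norm $-2$, then $(\chi\pm\tilde\chi)/2$ are lattice vectors whose norms are negative and add up to $-2$. So both have norm $-1$, which proves the claim.

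Let $e^\perp$ be a mirror containing $L$. Then $\chi\cdot e$ is odd and $(\chi\cdot e)^2<2$, so we may assume $\chi\cdot e=-1$. The vector $e'=\chi-e$ has norm $-1$ and is orthogonal to $e$. The complement of $\{e,e'\}$ in $\Lambda$ is orthogonal to $\chi$, hence even, and so no third mirror contains $L$. A characteristic vector of norm $-2$ in $L^\perp$ has odd product with both $e$ and $e'$, and must be $\pm e\pm e'$. So we are in case (c). Finally, $N\equiv4\pmod 8$ implies $N\ge20$.
\end{proof}

The lattice of a flat of kind (a) can be odd for any value of $n(L)$, and it can be even only if $n(L)\equiv2\pmod8$. We regard the form $G$ of Theorem \ref{thm:G} as an element of $A_{m(N-14),m}$, so that it has slope $N-14$. The hyperplanes of kind (b) miss the flats with $n(L)\le14$, and so they do not affect the description of its zeros.

\subsection*{The centers}
We define subsets $Z_s\subset V_+$ as follows.
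\begin{itemize}
\item For $1\le s\le N-14$, it is the union of the $L_+$ with $s(L)=s$.
\item For $s=N-13$, it is the union of the $L_+\cap\chi'^\perp$ with $n(L)=13$ and $\chi'$ a characteristic vector of $\Lambda_L$ of norm $-3$.
\item For $s=N-12$, it is the union of the $L_+\cap\chi'^\perp$ with $n(L)=12$ and $\chi'$ a characteristic vector of $\Lambda_L$ of norm $-2$.
\item For $s=N-10$, it is the union of the $L_+$ with $n(L)=10$ and $\Lambda_L$ even.
\end{itemize}
All of these are nonempty. For the last three, write $\Lambda$ as the orthogonal sum of $U^2\oplus E_8$ and $N-10$ copies of $\langle-1\rangle$, and take for $\chi'$ a sum of three or two of the generators of norm $-1$. Their images in $X$ have dimension $12$, $11$ and $10$.

We can now prove the conjecture of Laza and O'Grady. Their model $\Fcal(N,\beta)$ is our $X(1/\beta)$.

\begin{theorem}\label{thm:tower}
Let $N\ge15$.
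\begin{enumerate}
\item[(i)] The algebra $R$ is finite over the subalgebra generated by $M$, the form $G$ and the series $E_L$ with $n(L)\ge10$. In particular, $R(X,\lambda+\beta\Delta)$ is finitely generated for every rational $\beta\ge0$.
\item[(ii)] The walls are precisely $s=1,2,\dots,N-12$ and $s=N-10$.
\item[(iii)] At a wall $s$, the exceptional locus of $\pi_+:X(s_+)\to X(s)$ is the strict transform of $Z_s$. Its image is a curve if $s=N-14$ and is finite otherwise. For $s\ge2$ the wall crossing is a flip. For $s=1$, the map $\pi_+$ contracts the strict transform of $\Delta$.
\item[(iv)] For $s>N-10$, the morphism $X(s)\to X^*$ is the small modification on which $\Delta$ becomes $\QQ$-Cartier and relatively ample. For $s\le1$, the variety $X(s)$ is the Proj of the algebra of all forms with poles on $\Hcal$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $S$ be this subalgebra. The flats with $n(L)\ge10$ have the Koecher property, and we show by induction on $n(L)$ that their algebras $R^L$ are finite over $S$. If $n(L)=10$ and $\Lambda_L$ is odd, then $G$ has no zero on $L_+$, and Proposition \ref{prop:induction}(ii) applies. If $n(L)=10$ and $\Lambda_L$ is even, then $L$ contains no smaller flat, and Proposition \ref{prop:induction}(i) applies. The latter also gives the induction step. The case $L=V$ is our assertion.

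\smallskip
(ii) and (iii). The finite slopes of the generators are the integers $0,1,\dots,N-10$. So let $s$ be an integer with $1\le s\le N-10$. By Corollary \ref{cor:zeros}, the $E_L$ of slope $<s$ have the common zero set
\begin{equation}\label{eq:union}
Y_\infty\cup\bigcup_{s(L)\ge s}Y(L_+).
\end{equation}
If $s<N-14$, then this is $\{\sigma_-\ge s\}$, and the terms with $s(L)>s$ miss $Y^{ss}(s_+)$. If $s\ge N-14$, then these terms can be omitted from \eqref{eq:union}, because by Lemma \ref{lem:flats} a flat with $s(L)>s$ lies in one with $s(L)=s$. For $s=N-14$ the set \eqref{eq:union} is still $\{\sigma_-\ge s\}$.

For $s>N-14$ we must also impose the vanishing of $G$. By Lemma \ref{lem:zeros} we then get
\[
\{\sigma_-\ge s\}=Y_\infty\cup Y(W_s),
\]
where $W_s$ is the set of zeros of $G$ on the flats with $n(L)=N-s$. These zeros are given by Theorem \ref{thm:G}. If $n(L)=11$, then a vector of $\Lambda_L$ of norm $-1$ is characteristic precisely when its complement is even. So we find
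\[
W_{N-13}=Z_{N-13},\qquad W_{N-12}=Z_{N-12},\qquad W_{N-11}=W_{N-10}=Z_{N-10}.
\]
The last of these shows that $\sigma_-$ does not take the value $N-11$, and so $N-11$ is not a wall.

For every other $s$ in our range, we have shown that $\{\sigma_-\ge s\}$ and $Y(Z_s)$ have the same intersection with $Y^{ss}(s_+)$. Let $W$ be an irreducible component of $Z_s$. It lies in a flat $L$ with $s(L)=s$, and it lies in no smaller flat, since a vector of norm $-2$ or $-3$ is not a rational multiple of one of norm $-1$. Hence $E_L$ is not identically zero on $W$, and $W\not\subset W_{s_+}$. By \eqref{eq:center}, $\pi_+^{-1}\Phi_s$ is the strict transform of $Z_s$.

If $s\ne N-14$, then $E_L$ is the only generator of slope $\le s$ that survives on $W$. As in the proof of Theorem \ref{thm:general}, the strict transform of $W$ is then mapped to a point. If $s=N-14$, then $W=L_+$ and the survivors are $E_L$ and $G$, both of slope $s$. They are algebraically independent on $L_+$, because their zero sets differ: on an odd flat $L'\subset L$ with $n(L')=10$, the first vanishes and the second does not. So the image is a curve.

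In all cases $\dim\PP(W)\ge10$. So $s$ is a wall, and $\pi_+^{-1}\Phi_s$ is the exceptional locus. For $s\ge2$ the set $W_s$ has codimension $\ge2$, so that we have a flip by Lemma \ref{lem:small}. For $s=1$ we note that $Z_1$ is the support of $\Delta$.

\smallskip
(iv) Let $s>N-10$. The set $W_s$ is contained in $Z_{N-10}$. It is empty, because $E_L$ has no zero on an even flat $L$ with $n(L)=10$. By Lemma \ref{lem:small}, $X(s)$ contains $X$ with a complement of codimension $\ge2$, and we saw that $\Delta$ is ample relative to $X^*$.

Finally, let $F\in A_{d,m}$ with $m>0$ and $d<m$. The only generator of slope $<1$ is $E_V$, which vanishes on every $H_+$. Being integral over $S$, the element $F$ vanishes there too. So its poles have order at most $m-1$. It follows that a nonzero form of weight $d$ with poles on $\Hcal$ has $d\ge0$ and poles of order at most $d$. Hence for $\beta\ge1$ the ring $R(X,\lambda+\beta\Delta)$ consists of all forms with poles on $\Hcal$.
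\end{proof}

\begin{remark}
For $N\le26$ we can take $G=\Psi$, and Proposition \ref{prop:cusps} is not needed. In the case $N=20$ of double EPW sextics the critical values are
\[
\beta=\tfrac1{10},\ \tfrac18,\ \tfrac17,\ \tfrac16,\ \tfrac15,\ \tfrac14,\ \tfrac13,\ \tfrac12,\ 1 .
\]
Here the intersection of $H_h$ and $H_u$ has codimension two, but it lies on four hyperplanes and is therefore flipped already at $\beta=\frac14$.
\end{remark}

\begin{question}
Suppose that an arrangement has a flat that gives a compact curve in $X$, and that other members of the arrangement cross it. For one value of $\beta$ the class $\lambda+\beta\Delta$ may have degree zero on that curve. It is then a combination of $\lambda$ and of special points, and we see no reason for it to be torsion. Can one obtain in this way an arithmetic arrangement for which finite generation fails?
\end{question}

\end{document}
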